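\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\F{\mathbb F}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Ha{\mathbb H}
\newcommand\E{\mathbb E}
\newcommand\e{\varepsilon}
\newcommand\G{\Gamma}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A uniform Turing theorem]{Finite homogeneous spaces, symmetric spaces, and a uniform Turing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an irreducible Riemannian symmetric space of compact type and of diameter one. We prove that the Gromov--Hausdorff distance from $M$ to any finite homogeneous metric space is bounded below by an absolute constant. For compact simple Lie groups this is a dimension free form of the theorems of Turing and Gelander. It gives a positive answer to Benjamini's uniform gap problem for all irreducible symmetric spaces of compact type at once.
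\end{abstract}

\maketitle

\section{\bf Introduction}

The purpose of this paper is to prove the following.

\begin{theorem}\label{thm:gap}
There is an absolute constant $c>0$ such that
$$d_{GH}(M,X)\geq c\,\diam M$$
for every irreducible symmetric space $M$ of compact type and every finite homogeneous metric space $X$.
\end{theorem}

The terms in the statement are as follows.

\begin{defn}
A metric space is {\em homogeneous} if its isometry group is transitive. The {\em Gromov--Hausdorff distance} $d_{GH}(M,X)$ is the infimum of those $\delta$ for which there is a subset of $M\times X$, projecting onto both factors, any two elements $(x,\xi),(y,\eta)$ of which satisfy $|d(x,y)-d(\xi,\eta)|\le2\delta$. A connected Riemannian symmetric space is {\em irreducible of compact type} if its universal cover is compact and is neither a point nor a nontrivial Riemannian product.
\end{defn}

\noindent{\bf Remark:} We use the Riemannian distance on $M$, and $M$ need not be simply connected. Flat spaces have to be excluded, since a circle is a limit of cycles.
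\smallskip

The subject begins with Turing \cite{Tu}, who showed that a connected compact Lie group which can be approximated by finite groups is abelian. Gelander \cite{Ge} proved that a connected closed manifold which is a Gromov--Hausdorff limit of finite homogeneous spaces is a torus; see \cite{BFT} for the related theory of scaling limits of vertex transitive graphs. Gelander's theorem gives Theorem \ref{thm:gap} with a constant depending on $M$. The question of whether the constant survives as the dimension grows is Benjamini's uniform gap problem. It is formulated for the round spheres $S^n$ in \cite{Be}, where a lower bound of order $(\log n)^{-2}$ is proved. We know of no earlier estimate of this kind for the other families in Cartan's list. We single out the case considered by Turing.

\begin{corollary}
Let $K$ be a connected compact Lie group with simple Lie algebra and a bi-invariant Riemannian metric of diameter one. No finite group with a left invariant metric, and no rescaled finite connected vertex transitive graph, is at Gromov--Hausdorff distance less than $c$ from $K$.
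\end{corollary}

If $X$ is close to $M$, then the finite group $G$ of isometries of $X$ almost acts on $M$ by almost isometries. One would like to replace each almost isometry by a nearby isometry. This cannot be done uniformly in the dimension even on Euclidean balls, where there is a logarithmic loss \cite{Ma,Kal}. The logarithm in \cite{Be} comes from this step.

Our starting point is that an almost isometry of any compact symmetric space almost respects geodesic symmetries, with an error independent of the dimension. When the rank of $M$ is large, boundedly many symmetries nearly generate the connected isometry group. We then obtain almost representations of $G$ of dimension about $\sqrt{\dim M}$, and Jordan's theorem shows that $G$ is too small to be almost transitive.

The remaining spaces are Grassmannians of small rank, and there both steps fail. We instead lift almost isometries to frames, and use the spectral gap of Gauss space to show that each of them agrees with a true isometry at most points. The exceptional set need not be empty. However, the points where most elements of $G$ agree with their linear models lie close to a single orbit of a finite linear group, and this set of points is closed under geodesic symmetries. We show that these two properties are incompatible.

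\smallskip
\noindent{\bf Plan of the paper:} In section \ref{sec:defs} we state our results on almost actions and deduce Theorem \ref{thm:gap} from them. Section \ref{sec:prelim} contains the facts about symmetries and almost representations which are used in both cases. Spaces of large rank are treated in section \ref{sec:large} and Grassmannians in section \ref{sec:small}. These two sections are independent of each other. The appendix records the origin of several ingredients and the limits of the method.

\section{\bf Definitions and statements of main results}\label{sec:defs}

\begin{defn}
An {\em $\e$-action} of a group $G$ on a metric space $M$ is a family of maps $f_g:M\to M$, $g\in G$, such that for all $g,h\in G$ and $x,y\in M$
$$|d(f_gx,f_gy)-d(x,y)|\le\e,\qquad d(f_gf_hx,f_{gh}x)\le\e.$$
It is {\em transitive} if for all $x,y$ there is $g$ with $d(f_gx,y)\le\e$.
\end{defn}

It follows that $f_e$ is $2\e$-close to the identity and that each $f_g$ has $3\e$-dense image. When $M$ is compact we may precompose each $f_g$ with a finite valued Borel map close to the identity. At the cost of multiplying $\e$ by a constant, we therefore assume that the $f_g$ are Borel.

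\begin{theorem}\label{thm:action}
There is $\e_0>0$ such that no finite group has a transitive $\e_0$-action on an irreducible symmetric space of compact type and diameter one.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:gap} from Theorem \ref{thm:action}]
Let $\diam M=1$ and $d_{GH}(M,X)<\delta$. Choose maps $p:M\to X$ and $q:X\to M$ whose graphs lie in the corresponding subset of $M\times X$. Then $f_g=q\circ g\circ p$ is a transitive $4\delta$-action of the isometry group of $X$. Hence $\delta>\e_0/4$.
\end{proof}

\noindent{\bf On constants:} We argue by contradiction, with a sequence of spaces $M_\nu$ carrying transitive $\e_\nu$-actions of finite groups $G_\nu$, where $\e_\nu\to0$. We suppress $\nu$ and speak of a {\em transitive $o(1)$-action}. Each $o(1)$ tends to zero with $\nu$, uniformly in all points, group elements and subspaces which occur. Statements are made for large $\nu$, and positive constants $c,C$ do not depend on $\nu$. For points of $M$, we write $x\approx y$ if $d(x,y)=o(1)$. For maps into $M$, the same symbol refers to the uniform distance.
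\smallskip

Let $K$ be the simply connected compact group whose Lie algebra consists of the Killing fields of $M$. If $\dim M$ is large, then by Cartan's classification \cite[Chapter X]{He}, $K$ is a classical simple group or the product of two copies of one. We let $n(M)$ be the dimension of the defining complex representation of this simple group.

\begin{theorem}\label{thm:large}
Suppose $\diam M=1$, $n(M)\to\infty$ and $\rank M\ge\kappa\, n(M)$ for a fixed $\kappa>0$. Then there is no transitive $o(1)$-action of finite groups on $M$.
\end{theorem}

\begin{theorem}\label{thm:small}
Let $\F$ be $\R$, $\C$ or $\Ha$. Let $M$ be the Grassmannian of $k$-planes in $\F^n$, or of oriented $k$-planes in $\R^n$, scaled to diameter one, and suppose $k\geq1$ and $k/n\to0$. Then there is no transitive $o(1)$-action of finite groups on $M$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:action} from Theorems \ref{thm:large} and \ref{thm:small}]
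Suppose there is a transitive $o(1)$-action. If $\dim M$ is bounded along a subsequence, we may assume that $M$ is fixed, as there are finitely many spaces in each dimension. Pick $o\in M$ and for $g\neq h$ put
$$d'(g,h)=\e+\max_{a\in G}d(f_{ag}o,f_{ah}o).$$
This left invariant metric on $G$ differs from $d(f_go,f_ho)$ by at most $4\e$. So $M$ is a limit of finite homogeneous spaces, and is a torus by \cite{Ge}. This is impossible because $\pi_1(M)$ is finite.

Thus $n(M)\to\infty$. After passing to a subsequence, either Theorem \ref{thm:large} applies or $\rank M/n(M)\to0$. In the second case Cartan's list shows that $M$ is locally isometric to a Grassmannian with $k/n\to0$. For $k<n/2$, distinct $k$-planes define distinct involutions of the Lie algebra of $K$. So $M$ covers the Grassmannian, and Theorem \ref{thm:small} applies.
\end{proof}

\section{\bf Geodesic symmetries and almost representations}\label{sec:prelim}

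\subsection{\bf Almost isometries and symmetries}
In this subsection $M$ has bounded diameter and carries a transitive $o(1)$-action of $G$. We give $K$ the multiple of the Killing metric for which the orbit maps $K\to M$ are Riemannian submersions. Let $\ell(a)$ be the distance from $a\in K$ to the identity, so that $d(x,ax)\le\ell(a)$ for every $x$. Let $s_x$ be the geodesic symmetry at $x$. The transvection $s_xs_y$ is induced by an element $a\in K$ with $\ell(a)\le2d(x,y)$. Therefore
\begin{equation}\label{eq:lip}
d(s_xz,s_yw)\le2d(x,y)+d(z,w).
\end{equation}

\begin{lemma}\label{lem:sym}
For $f=f_g$ and $x\in M$ we have $f\circ s_x\approx s_{fx}\circ f$.
\end{lemma}

\begin{proof}
Given $y$, let $\gamma:\R\to M$ be a geodesic with $\gamma(0)=x$ and $\gamma(1)=y$ which minimizes on $[0,1]$. Applying transvections, we see that it minimizes on every interval of length one. Put $y_j=f(\gamma(j/2))$ and $l=d(x,y)/2$.

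Let $a,b\in T_{y_j}M$ be shortest vectors with $\exp a=y_{j-1}$ and $\exp b=y_{j+1}$. Then $|a|,|b|\le l+\e$. Since $M$ has nonnegative curvature, Toponogov's hinge theorem \cite[Chapter 2]{CE} gives
$$|a-b|\ge d(y_{j-1},y_{j+1})\ge2l-\e.$$
By the parallelogram law, $|a+b|^2\le12l\e+4\e^2$. Applying the hinge theorem to $-a$ and $b$, we obtain
$$d(s_{y_j}y_{j-1},y_{j+1})\le|a+b|=o(1).$$
Let $z_j$ be equally spaced points on a geodesic with $z_0=y_0$ and $z_1=y_1$. They satisfy $z_{j\pm1}=s_{z_j}z_{j\mp1}$, so \eqref{eq:lip} gives $y_j\approx z_j$ for $|j|\le2$. Hence $f(s_xy)=y_{-2}\approx s_{z_0}z_2\approx s_{fx}(fy)$.
\end{proof}

\begin{lemma}\label{lem:index}
The restriction of the $o(1)$-action to a subgroup $G_0$ of bounded index is a transitive $o(1)$-action.
\end{lemma}

\begin{proof}
Fix $o\in M$. The function $\varphi(x)=\min_{h\in G_0}d(x,f_ho)$ is continuous, takes the value $0$, and changes by $o(1)$ under each $f_h$ with $h\in G_0$. By transitivity, each of its values is within $o(1)$ of one of $[G:G_0]$ numbers. Its range is an interval, so $\varphi=o(1)$. The lemma follows.
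\end{proof}

We also record the concentration inequality of Gromov and Milman, in the form given in \cite{Le}. On a closed connected manifold with Ricci curvature at least $R>0$, a $1$-Lipschitz function differs from its mean by more than $t$ on a set of normalized volume at most $2e^{-Rt^2/2}$. Write $\|A\|$ for the unnormalized Hilbert--Schmidt norm of a matrix. A classical simple group of $n\times n$ matrices with the metric $\|\cdot\|/\sqrt k$ has Ricci curvature at least $cnk$. So on such a group, on its covers, and on their homogeneous spaces with the quotient metric,
\begin{equation}\label{eq:conc}
\mu\Big\{\,\big|\varphi-\textstyle\int\varphi\,d\mu\big|>t\,\Big\}\le2e^{-cnkt^2}
\end{equation}
for $1$-Lipschitz $\varphi$. Here and below $\mu$ is the invariant probability measure. The same holds for a product of two such groups.

\subsection{\bf Almost representations of compact groups}
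The next lemma is due to Gowers and Hatami \cite{GH} for finite groups. We need compact groups, multipliers and all three fields, so we reproduce the dilation argument of \cite{DOT}. Over $\Ha$, traces are understood to be real parts of traces.

\begin{lemma}\label{lem:GH}
Let $H$ be a compact Lie group, possibly finite, and $\phi:H\to U(n,\F)$ a Borel map. Let $\sigma$ be a Borel $2$-cocycle on $H$ with values in the unit circle if $\F=\C$, and let $\sigma=1$ otherwise. Suppose that
$$\|\phi(g)\phi(h)-\sigma(g,h)\phi(gh)\|\le\eta$$
for all $g,h$. Then there are a Borel map $\rho:H\to U(m,\F)$ with $\rho(g)\rho(h)=\sigma(g,h)\rho(gh)$ and a linear contraction $V:\F^n\to\F^m$ such that $|m-n|\le16\eta^2$ and
$$\|1-V^*V\|\le4\eta,\qquad\|1-VV^*\|\le4\eta,\qquad\|\rho(g)V-V\phi(g)\|\le\eta.$$
\end{lemma}

\begin{proof}
On $L^2(H,\F^n)$ put $(R_g\xi)(h)=\sigma(h,g)\xi(hg)$, so that $R_gR_h=\sigma(g,h)R_{gh}$. The isometry $(V_0a)(h)=\phi(h)a$ satisfies $\|R_gV_0-V_0\phi(g)\|\le\eta$. Let $P=V_0V_0^*$ and $Q=\int R_gPR_g^*\,dg$. Then $Q$ commutes with every $R_g$, and $\|Q-P\|\le2\eta$.

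The spectral projection $E$ of $Q$ for $[1/2,1]$ minimizes $\tr E(1-2Q)$ among projections of finite rank, so it is a nearest such projection to $Q$. Hence $\|E-P\|\le4\eta$, and the ranks of $E$ and $P$ differ by at most $\|E-P\|^2$. Let $\rho$ be the restriction of $R$ to the range of $E$, and let $V=EV_0$.
\end{proof}

For complex matrices of size $n$, or of size $(1+o(1))n$, put $\|A\|_2=\|A\|/\sqrt n$. We write $A\sim B$ if $\|A-\lambda B\|_2=o(1)$ for some $\lambda\in\C$ of modulus one.

\begin{corollary}\label{cor:GH}
Let $H$ be a finite group or a simply connected compact Lie group. Let $\phi:H\to U(n)$ be Borel with $\phi(g)\phi(h)\sim\phi(gh)$. Then there are a finite central extension $\tilde H$ of $H$, equal to $H$ in the second case, and a continuous unitary representation $\rho$ of $\tilde H$ on $\C^m\supset\C^n$, such that $m=(1+o(1))n$ and $\rho(\tilde g)\sim\phi(g)\oplus1$ whenever $\tilde g$ lies over $g$.
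\end{corollary}

\begin{proof}
We first correct the scalars by averaging, as in \cite{Kaz}. Let $\sigma_0(g,h)$ be the phase of $\tr\big(\phi(gh)^*\phi(g)\phi(h)\big)$. By associativity its coboundary is $e^{i\beta}$ with $\beta=o(1)$. The coboundary of $\beta$ is small and lies in $2\pi\mathbb Z$, so it vanishes. Therefore $\beta$ is the coboundary of $\alpha(g,h)=\int\beta(t,g,h)\,dt$, and $\sigma=\sigma_0e^{-i\alpha}$ is a cocycle within $o(1)$ of $\sigma_0$.

Apply Lemma \ref{lem:GH} with $\eta=o(\sqrt n)$. The resulting Borel homomorphism $H\to PU(m)$ is continuous. It lifts to $SU(m)$ if $H$ is simply connected, and if $H$ is finite we let $\tilde H$ be its fiber product with $SU(m)$. If $m<n$, add a trivial summand of dimension $n-m$. Finally replace $V$ by the isometry in its polar decomposition, which changes it by $o(\sqrt n)$, and use this isometry to embed $\C^n$ in $\C^m$.
\end{proof}

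\section{\bf Proof of Theorem \ref{thm:large}}\label{sec:large}

Put $n=n(M)$ and assume, as we may, that $\kappa\le1/2$. Let $\pi_1,\dots,\pi_t$ be the nontrivial irreducible representations of $K$ of dimension less than $2n$, up to equivalence. These are the defining representations of the simple factors and their duals. Thus $t\le4$ and each has dimension $n$. We rescale so that the metric on $K$ is given by
$$|\xi|^2=\sum_i\|d\pi_i(\xi)\|_2^2.$$
The diameters of $K$ and $M$ are then bounded, so we still have a transitive $o(1)$-action.

For $a\in K$ put
$$[a]=\max_i\min_{|\lambda|=1}\|\pi_i(a)-\lambda\|_2.$$
This function is subadditive, is at most $\ell(a)$, and vanishes on the center. It is invariant under inversion and under all automorphisms of $K$. In particular it is defined on the image of $K$ in the isometry group of $M$, where it is invariant under conjugation by symmetries. As $\int|\tr\pi_1|^2=1$, some $a$ has $[a]\ge1$.

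\subsection{\bf Generation by symmetries}

\begin{lemma}\label{lem:gen}
For each $\delta>0$ there is $N=N(\delta,\kappa)$ such that every element of $K$ is within distance $\delta$ of a product of $N$ elements, each of which acts on $M$ as some $s_xs_y$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the algebra of infinitesimal transvections along a maximal flat, and let $\mathfrak t\supset\mathfrak a$ be a Cartan subalgebra of $K$. Every conjugate of an element of $\exp\mathfrak a$ acts as some $s_xs_y$. It suffices to treat elements of $\exp\mathfrak t$.

Average the orthogonal projection $P_{\mathfrak a}$ of $\mathfrak t$ over the Weyl group. By Schur's lemma the result is the scalar $\dim\mathfrak a/\dim\mathfrak t$ if $K$ is simple. If $K$ has two factors, then $\mathfrak a$ is the antidiagonal and the result is $1/2$. So for any subspace $Z\subset\mathfrak t$, some Weyl element $w$ has $\tr(P_{Z^\perp}P_{w\mathfrak a})\ge\kappa\dim Z^\perp$. The rank of this operator is at least its trace, so the codimension of $Z+w\mathfrak a$ is at most $(1-\kappa)\dim Z^\perp$.

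After $N$ steps we obtain a sum $Z$ of $N$ translates of $\mathfrak a$ of codimension $q\le2n(1-\kappa)^N$. Some $q$ simple coroots span a complement to $Z$. Each element of $\exp\mathfrak t$ thus differs from an element of $\exp Z$ by $\exp\xi$, where $\xi$ is a combination of these coroots with coefficients in $[-\pi,\pi]$. In the defining representations $\xi$ has $O(q)$ nonzero eigenvalues, all bounded. So $|\xi|^2\le Cq/n$, which is less than $\delta^2$ for large $N$.
\end{proof}

\begin{lemma}\label{lem:schur}
Let $u\in U(n)$ and $a\in K$.
\begin{enumerate}
\item If $\pi_i(b)\sim u\pi_j(b)u^*$ for all $b\in K$, then $i=j$ and $u\sim1$.
\item If $[aba^{-1}b^{-1}]=o(1)$ for all $b=s_xs_y$, then $[a]=o(1)$.
\item If $ax\approx x$ for all $x\in M$, then $[a]=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every element of a connected compact semisimple group is a commutator \cite{Go}, and scalars cancel in commutators. So in (1) we have $\|\pi_i(b)u\pi_j(b)^*-u\|_2=o(1)$ for all $b$. Averaging over $b$ shows that $u$ is within $o(1)$ of an intertwiner, and Schur's lemma applies.

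In (2), Lemma \ref{lem:gen} gives $[aba^{-1}b^{-1}]\le2\delta+N(\delta,\kappa)\,o(1)$ for all $b\in K$ and every $\delta$. So this quantity is $o(1)$, and (1) applies with $u=\pi_i(a)$.

For (3), note that $a(s_xs_y)a^{-1}=(s_{ax}s_x)(s_xs_y)(s_ys_{ay})$ and that $[s_{ax}s_x]\le2d(ax,x)$. Now use (2).
\end{proof}

\subsection{\bf Almost automorphisms and counting}

\begin{proposition}\label{prop:auto}
There are Borel maps $\Phi_g:K\to K$ with $f_g\circ a\approx\Phi_g(a)\circ f_g$ for all $a\in K$. Furthermore there are a subgroup $G_0$ of index at most $24$ and matrices $u_{g,i}\in U(n)$ such that, for $g,h\in G_0$ and all $i$ and $a$,
$$\pi_i(\Phi_g(a))\sim u_{g,i}\pi_i(a)u_{g,i}^*,\qquad u_{gh,i}\sim u_{g,i}u_{h,i}.$$
\end{proposition}

\begin{proof}
By Lemma \ref{lem:sym}, $f_g$ intertwines a product of boundedly many symmetries with another such product, up to $o(1)$. Together with Lemma \ref{lem:gen}, in which $\delta$ is arbitrary, this gives $\Phi_g(a)$. We make $\Phi_g$ Borel by taking it constant on the pieces of a fine finite Borel partition.

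Since $f_g$ has $o(1)$-dense image, the action of $\Phi_g(a)$ on $M$ is determined up to $o(1)$. In the same sense we have $\Phi_g(ab)\approx\Phi_g(a)\Phi_g(b)$, $\Phi_g\Phi_h\approx\Phi_{gh}$ and $\Phi_e\approx\mathrm{id}$. By Lemma \ref{lem:schur}(3), these relations hold up to $\sim$ after applying $\pi_i$.

Corollary \ref{cor:GH} now approximates $\pi_i\circ\Phi_g$ by a representation of $K$ of dimension $(1+o(1))n$. It is nontrivial because $\Phi_g\Phi_{g^{-1}}\approx\mathrm{id}$. So it is equivalent to the sum of some $\pi_j$ and a trivial representation of dimension $o(n)$. Compress the equivalence to $\C^n$ and take its unitary polar factor $u_{g,i}$. Then
$$\pi_i(\Phi_g(a))\sim u_{g,i}\pi_j(a)u_{g,i}^*.$$
By Lemma \ref{lem:schur}(1), $j$ is determined by $g$ and $i$, and we obtain a right action of $G$ on $\{1,\dots,t\}$. Let $G_0$ be its kernel. The last assertion follows from $\Phi_g\Phi_h\approx\Phi_{gh}$ and Lemma \ref{lem:schur}(1).
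\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Consider the $K$-invariant pseudometric $d'(x,y)=[s_xs_y]$ on $M$. It satisfies $d'\le2d$. We estimate its covering numbers in two ways.

By Lemma \ref{lem:gen} with $\delta=1/2$, applied to an element with $[a]\ge1$, the $d'$-diameter of $M$ is at least some $c_0>0$. The mean of $d'(x,\cdot)$ does not depend on $x$, so it is at least $c_0/2$ by the triangle inequality. By \eqref{eq:conc} with $k=n$, every $d'$-ball of radius $c_0/4$ has measure at most $2e^{-cn^2}$.

On the other hand, a finite subgroup of $U(m)$ with $m\geq71$ has an abelian subgroup of index at most $(m+1)!$ \cite{Co}. Diagonalizing this subgroup, we cover the group by $e^{O(m\log m)}$ sets of diameter $1/m$ in the operator norm. Apply this and Corollary \ref{cor:GH} to each map $g\mapsto u_{g,i}$. We obtain a partition of $G_0$ into $e^{O(n\log n)}$ classes such that $u_{g,i}\sim u_{h,i}$ for all $i$ whenever $g,h$ are in the same class.

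Let $g,h$ be in the same class and put $l=g^{-1}h$. Then $u_{l,i}\sim1$, so $[\Phi_l(a)a^{-1}]=o(1)$ for all $a$. Write $x'=f_lx$ and $z_x=s_xs_{x'}$. Taking $a=s_xs_y$ and using Lemma \ref{lem:sym}, we obtain $[s_{x'}s_{y'}s_ys_x]=o(1)$. Conjugating by $s_x$ gives
$$[z_xz_y^{-1}]=o(1)\qquad\text{for all }x,y.$$
Fix $o\in M$. Since $s_xz_xs_x=z_x^{-1}$, it follows that $[s_xz_os_x\,z_o]=o(1)$ for every $x$. Thus every symmetry almost inverts $z_o$, and every $s_xs_y$ almost commutes with it. By Lemma \ref{lem:schur}(2), $d'(o,f_lo)=[z_o]=o(1)$.

By Proposition \ref{prop:auto} and Lemma \ref{lem:sym}, $f_g$ changes $d'$ by $o(1)$. Hence $d'(f_go,f_ho)=o(1)$. By Lemma \ref{lem:index}, $M$ is therefore covered by $e^{O(n\log n)}$ balls of $d'$-radius $o(1)$. This contradicts the bound on their measure.
\end{proof}

\section{\bf Proof of Theorem \ref{thm:small}}\label{sec:small}

In this section $|A|=\|A\|/\sqrt k$, and for matrices $A\approx B$ means $|A-B|=o(1)$. For $x\in M$, let $P_x$ be the orthogonal projection onto the underlying plane and let $r_x=1-2P_x$. We rescale $M$ so that $x\mapsto P_x$ is an isometric immersion for $|\cdot|$. The diameter is then bounded, and $|P_x-P_y|\le d(x,y)$. The symmetry $s_x$ is induced by $-r_x$, so $s_xs_y$ is induced by $r_xr_y$.

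Let $\Sigma$ be the set of $n\times k$ matrices $v$ over $\F$ with $v^*v=1$. We call $v$ a {\em frame} for $x$ if $P_x=vv^*$. For a subspace $W\subset\F^n$, let $H(W)$ be $SO(W)$, $SU(W)$ or $Sp(W)$ according to $\F$, acting trivially on $W^\perp$.

\subsection{\bf Lifting almost isometries to frames}

\begin{lemma}\label{lem:lowrank}
Fix an integer $j\ge2$ and let $2k\le\dim W\le jk$.
\begin{enumerate}
\item Every element of $H(W)$ is a product of at most $3j$ elements $r_xr_y$ with $x,y\subset W$.
\item If $u$ is unitary and is the identity on $W^\perp$, then
$$|u-1|\le2\sqrt j\,\max_x|uP_xu^*-P_x|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Call an element a {\em layer} if, in some orthonormal basis of $W$, it is a direct sum of real $2\times2$ rotation matrices and an identity matrix. A layer with at most $k$ rotations has the form $r_xr_y$, so any layer is a product of at most $j$ such elements. Over $\R$ every element of $H(W)$ is a layer. Over $\C$ the matrix $\mathrm{diag}(z,\bar z)$ is conjugate to a rotation, so by telescoping every diagonal matrix of determinant one is a product of two layers. Over $\Ha$ the matrix $\mathrm{diag}(z,z)$ is also conjugate to a rotation, so every complex diagonal unitary matrix is a product of three layers. Each element is conjugate into the maximal torus, and (1) follows.

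For (2), let $e_1,\dots,e_k$ be the $k$ vectors of an orthonormal basis of $W$ which $u$ moves most. Let $e_1',\dots,e_k'\in W^\perp$ be orthonormal, and let $x$ be spanned by the $e_i+e_i'$. Then $(uP_xu^*-P_x)e_i'=(ue_i-e_i)/2$, which gives the inequality.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $f=f_g$. Then $|P_{fx}-P_{fy}|=|P_x-P_y|+o(1)$. After composing $f$ with complex conjugation if necessary when $\F=\C$, there is a map $F$ from $\Sigma$ to the $n\times k$ contractions such that
\begin{enumerate}
\item $|F(v)-F(v')|=|v-v'|+o(1)$,
\item $F(vw)=F(v)w$ for $w\in U(k,\F)$,
\item $P_{fx}\approx F(v)F(v)^*$ whenever $v$ is a frame for $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $W$ {\em admissible} if $98k\le\dim W\le100k$. For admissible $W$ and $u\in H(W)$, write $u$ as in Lemma \ref{lem:lowrank}(1) and replace each $r_x$ by $r_{fx}$. By Lemma \ref{lem:sym}, the resulting unitary matrix $\Phi(u)$ satisfies
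$$\rank(\Phi(u)-1)\le600k,\qquad P_{f(uz)}\approx\Phi(u)P_{fz}\Phi(u)^*\quad(z\in M).$$
Since $f$ has $o(1)$-dense image, Lemma \ref{lem:lowrank}(2) shows that these properties determine $\Phi(u)$ up to $\approx$, independently of $W$. It also shows that $\Phi(uu')\approx\Phi(u)\Phi(u')$. As before we may take $\Phi$ to be Borel on $H(W)$.

We first claim that there is a contraction $J_W:W\to\F^n$, which is linear or, if $\F=\C$, possibly conjugate linear, with
\begin{equation}\label{eq:J}
J_W^*J_W\approx1,\qquad\Phi(u)-1\approx J_W(u-1)J_W^*\quad(u\in H(W)).
\end{equation}
Lemma \ref{lem:GH} with $\eta=o(\sqrt k)$ and $\sigma=1$ gives a representation $\rho$ of $H(W)$ over $\F$, and a contraction $V$, with
$$\Phi(u)-1\approx V^*(\rho(u)-1)V,\qquad\rho(u)-1\approx V(\Phi(u)-1)V^*.$$
In particular $|\rho(u)-1|^2\le2400+o(1)$. The mean of $\|\rho(u)-1\|^2$ is twice the dimension of the nontrivial part of $\rho$, so this dimension is at most $13d$, where $d=\dim W\geq98$. Apart from the trivial representation, the defining one and its dual, every irreducible complex representation of $H(W)$ has dimension at least $d(d-1)/2>26d$. So the nontrivial part of $\rho$ is a sum of $p$ copies of $W$ or its conjugate, for some $p\geq0$.

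For orthogonal $x,y\subset W$ we have $|r_xr_y-1|^2=8$. Hence
\begin{equation}\label{eq:mult}
8p+o(1)=|r_{fx}r_{fy}-1|^2=4|P_{fx}-P_{fy}|^2=8-8|P_{fx}P_{fy}|^2,
\end{equation}
and $p\le1$. If $p=0$, then $f$ maps three mutually orthogonal planes close to a single fiber of $z\mapsto P_z$. A fiber has at most two points, so this contradicts the distance estimate for $f$. Thus $p=1$, and we take for $J_W$ the embedding of $W$ followed by $V^*$. This proves the claim.

By \eqref{eq:mult} we also have $P_{fx}P_{fy}\approx0$. Applying \eqref{eq:J} to $r_xr_y=1-2P_x-2P_y$, we find that $P_{fx}+P_{fy}\approx J_W(P_x+P_y)J_W^*$. Using this for the three pairs among three mutually orthogonal planes gives
\begin{equation}\label{eq:PJ}
P_{fx}\approx J_WP_xJ_W^*\qquad(x\subset W).
\end{equation}
Any two planes lie in an admissible subspace, so the first assertion of the proposition follows.

Next we show that $J_W$ is essentially unique. Suppose $J$ and $J'$ both satisfy \eqref{eq:J}. Averaging over $u$ gives $JJ^*\approx J'J'^*$, and so $JuJ^*\approx J'uJ'^*$. It follows that $Q=J^*J'$ satisfies $uQ\approx Qu$ and $JQ\approx J'$. By averaging again, $Q$ is close to an operator commuting with $H(W)$. Such an operator is a scalar in the center of $\F$ if it is linear, and is zero if it is conjugate linear. Therefore $J$ and $J'$ have the same type, and $J'\approx\lambda J$ for a central scalar $\lambda$ of modulus one.

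Fix $W_0$ of dimension $98k$. Composing $f$ with conjugation if necessary, we may assume that $J_{W_0}$ is linear. For each admissible $W\supset W_0$, the map $J_W$ is then linear, and we multiply it by a scalar so that $J_W|_{W_0}\approx J_{W_0}$. By uniqueness, $J_W|_{W'}\approx J_{W'}$ whenever $W_0\subset W'\subset W$. Define $F(v)=J_Wv$, where $W$ is the sum of $W_0$ and the range of $v$. Then (2) is clear and (3) is \eqref{eq:PJ}. For (1), compute $F(v)$ and $F(v')$ in one admissible subspace containing $W_0$ and both ranges.
\end{proof}

\subsection{\bf Linearization at most points}
Let $Z$ be an $n\times k$ matrix of independent standard Gaussians over $\F$, scaled so that each entry has variance $1/n$. Then $\E|Z|^2=1$, and the polar factor $v$ of $Z$ is uniformly distributed on $\Sigma$. Let $A$ be a linear contraction of $\F^n$, and put $\tau(A)=\frac1n\tr A$. The $k\times k$ matrix $Z^*AZ$ has mean $\tau(A)1$, and its entries have variance $O(1/n)$. Taking $A=1$ we obtain
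$$\E|Z-v|^2\le\E|Z^*Z-1|^2=O(k/n).$$
Consequently
\begin{equation}\label{eq:gauss}
\E|Z-v|^2=o(1),\qquad\E|v^*Av-\tau(A)1|=o(1).
\end{equation}
The same holds for conjugate linear $A$, with $0$ in place of $\tau(A)$.

\begin{proposition}\label{prop:linear}
There are a subgroup $G_0$ of index at most two and matrices $u_g\in U(n,\F)$, $g\in G_0$, such that
$$\int_M|P_{f_gx}-u_gP_xu_g^*|\,d\mu(x)=o(1),\qquad|\tau(u_{gh}^*u_gu_h)|=1-o(1).$$
\end{proposition}

\begin{proof}
Let $F$ be as in Proposition \ref{prop:lift}, with error at most $\eta=o(1)$ in (1). Its restriction to a maximal $\sqrt\eta$-separated subset of $\Sigma$ is $(1+\sqrt\eta)$-Lipschitz. By Kirszbraun's theorem this restriction extends to a $(1+\sqrt\eta)$-Lipschitz self-map $\hat F$ of the real Euclidean space of $n\times k$ matrices, and $\hat F\approx F$ on $\Sigma$. Since $F$ is odd, \eqref{eq:gauss} gives $\E\hat F(Z)\approx0$ and $\E|\hat F(Z)|^2=1+o(1)$.

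Let $\hat F=\sum_j\hat F_j$ be the Hermite expansion, and let $L$ be the real dimension of the matrix space. Then
$$\sum_jj\,\E|\hat F_j(Z)|^2=\frac1L\,\E\|D\hat F(Z)\|^2\le1+o(1).$$
Subtracting $\sum_{j\geq1}\E|\hat F_j(Z)|^2=1+o(1)$, we see that the terms with $j\ge2$ contribute $o(1)$. Hence
$$\E|\hat F(Z)-TZ|^2=o(1),$$
where $T=\E\,D\hat F(Z)$ is real linear and has operator norm at most $1+o(1)$.

By Proposition \ref{prop:lift}(2), the same estimate holds for each map $Y\mapsto T(Yw)w^{-1}$ with $w\in U(k,\F)$, and so for their average. This average commutes with right multiplication by $U(k,\F)$, hence with all right multiplications. It is therefore left multiplication by a matrix $A$. The operator norm of $A$ is at most $1+o(1)$, and $\tau(A^*A)=\E|AZ|^2=1+o(1)$. So $A$ differs by $o(\sqrt n)$ in Hilbert--Schmidt norm from a unitary matrix. By Proposition \ref{prop:lift}(3), the first estimate now holds for every $g\in G$, with $u_g$ unitary or antiunitary.

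Each $u_h$ acts on $M$ preserving $\mu$, and $f_g$ almost preserves the distance between projections. It follows that $w=u_{gh}^*u_gu_h$ satisfies $\int|wP_xw^*-P_x|\,d\mu=o(1)$. Equivalently, $\E|v^*wv|^2=1-o(1)$. By \eqref{eq:gauss}, $w$ is linear and $|\tau(w)|=1-o(1)$. The elements $g$ with $u_g$ linear thus form the required subgroup.
\end{proof}

\subsection{\bf Finite linear groups}
We use the following consequence of the classification of finite simple groups, which Green \cite[Section 4]{Gr} derives from work of Collins. If $d$ is large and a finite primitive subgroup of $U(d)$ has order at least $e^{d/\log d}$ modulo scalars, then it has a normal subgroup isomorphic to the alternating group $A_q$, for some $q\ge cd/\log^4d$. Put $\theta=1/100$.

\begin{lemma}\label{lem:finite}
Let $\rho$ be a unitary representation of a finite group $\G$ on $\C^m$, where $m\to\infty$. Then one of the following holds.
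\begin{enumerate}
\item There is a subspace $B$ with $\dim B\ge\theta m$ such that, up to scalars of modulus one, there are only $e^{o(m)}$ operators $P_B\rho(\gamma)$, $\gamma\in\G$.
\item There is a finite family of subspaces $B_i$, permuted by $\G$, such that $\dim B_i\le\theta m$ and $1\le\sum_iP_{B_i}\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every irreducible representation is induced from a primitive one. So $\C^m$ is an orthogonal sum of subspaces permuted by $\G$, on each of which its stabilizer acts primitively. Let $B$ be one of them, of dimension $d>\theta m$. Its stabilizer has index at most $1/\theta$. If (1) fails, the image of the stabilizer in $U(B)$ therefore has a normal subgroup $A_q$ as above.

By Clifford's theorem $B$ is isotypic under $A_q$. For large $q$, the only nontrivial irreducible representation of $A_q$ of dimension less than $q(q-3)/2$ is the standard one of dimension $q-1$, so $B$ is a multiple of it. The fixed spaces of the $q$ point stabilizers in $A_q$ have dimension $d/(q-1)\le\theta m$, and the projections onto them add up to $\frac q{q-1}P_B$. The stabilizer of $B$ permutes these spaces because $\mathrm{Aut}(A_q)=S_q$. Replace $B$ and its translates by these spaces and their translates. Doing this for every orbit of large summands gives (2).
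\end{proof}

\subsection{\bf Conclusion of the proof}
By Lemma \ref{lem:index} we may assume $G=G_0$. We regard matrices over $\F$ as complex matrices in the usual way. Thus $\F^n$ is replaced by $\C^N$ and $P_x$ has rank $k'$, where $(N,k')$ is $(2n,2k)$ if $\F=\Ha$ and $(n,k)$ otherwise. The norm $|\cdot|$ comes from the inner product $\langle A,B\rangle=\frac1{k'}\tr A^*B$, and $\int P_x\,d\mu=(k'/N)1$.

Apply Corollary \ref{cor:GH} to $g\mapsto u_g$. We obtain a finite group $\G$ mapping onto $G$, to which we pull back the $o(1)$-action, and a representation $\rho$ of $\G$ on $\C^m\supset\C^N$ with $m=(1+o(1))N$. Define
$$\Delta(x)=\frac1{\#\G}\sum_{\gamma\in\G}|P_{f_\gamma x}-\rho(\gamma)P_x\rho(\gamma)^*|.$$
For any operator $A$ on $\C^m$ we have $\int|AP_x|^2d\mu\le\|A\|^2/N$. Proposition \ref{prop:linear} therefore gives $\int\Delta\,d\mu=o(1)$. Fix $x_0$ with $\Delta(x_0)=o(1)$, and let $\mathcal O$ be the orbit of $P_{x_0}$ under conjugation by $\rho(\G)$.

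\begin{lemma}\label{lem:orbit}
For all $x,y\in M$,
$$\dist(P_y,\mathcal O)\le\Delta(y)+o(1),\qquad\Delta(s_xy)\le4\Delta(x)+\Delta(y)+o(1).$$
\end{lemma}

\begin{proof}
Choose $h\in\G$ with $f_hx_0\approx y$. Then $P_{f_\gamma y}\approx P_{f_{\gamma h}x_0}$ for all $\gamma$. Compare the two sides with $\rho(\gamma)P_y\rho(\gamma)^*$ and $\rho(\gamma h)P_{x_0}\rho(\gamma h)^*$, whose distance does not depend on $\gamma$, and average over $\gamma$. This gives
$$|P_y-\rho(h)P_{x_0}\rho(h)^*|\le\Delta(y)+\Delta(x_0)+o(1).$$
The second inequality follows from Lemma \ref{lem:sym} and the identity $P_{s_xy}=(1-2P_x)P_y(1-2P_x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
By Lemma \ref{lem:orbit}, $P_x$ is within $o(1)$ of $\mathcal O$ for all $x$ outside a set of measure $o(1)$. We rule out the two cases of Lemma \ref{lem:finite}.

In case (1) there are $e^{o(n)}$ operators $A=P_BQP_B$ with $Q\in\mathcal O$. For each of them, $x\mapsto\langle P_x,A\rangle$ is $1$-Lipschitz and has mean at most $k'/N=o(1)$. By \eqref{eq:conc}, outside a set of measure $o(1)$ all these functions are less than $\theta^2/8$.

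The function $\frac1{k'}\tr P_BP_x$ takes values in $[0,1]$ and has mean at least $\theta-o(1)$. So it is at least $\theta/2$ on a set of measure at least $\theta/3$. On this set $|P_BP_xP_B|\ge\theta/2$, by the Cauchy--Schwarz inequality. If also $P_x\approx Q\in\mathcal O$, then
$$\langle P_x,P_BQP_B\rangle=|P_BP_xP_B|^2+o(1)\ge\theta^2/4-o(1).$$
This is a contradiction.

In case (2) put $w_i=\dim B_i/m$, so that $1\le\sum w_i\le2$. For a matrix $Y$ with $m$ rows define
$$\psi(Y)=\min\Big\{\Big(\sum_{i\in I}|P_{B_i}Y|^2\Big)^{1/2}:\ \sum_{i\in I}w_i\ge\theta\Big\}.$$
This function is $\sqrt2$-Lipschitz, and $\psi(P_x)=\psi(v)$ if $v$ is a frame for $x$. It takes a constant value $\psi_0$ on $\mathcal O$.

We first show that $\psi_0$ is bounded below. A nonzero positive semidefinite quadratic form $q$ in Gaussian variables satisfies
$$\Pr(q\le t\,\E q)\le e^{1/2}\,\E e^{-q/(2t\E q)}\le\sqrt{et}.$$
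The forms $q_i=|P_{B_i}Z|^2$ have means $\frac1N\tr P_{B_i}P_{\C^N}$. Since $\sum P_{B_i}\le2$ and $m-N=o(m)$, the indices with $\E q_i<w_i/2$ have total weight $o(1)$. Fix $t>0$ with $2\sqrt{et}\le\theta/8$. By Markov's inequality, with probability at least $1/2$ the remaining indices with $q_i\le t\,\E q_i$ have total weight at most $\theta/4$. On this event $\psi(Z)^2\ge t\theta/4$. Outside an event of probability $o(1)$ we have $\psi(Z)=\psi_0+o(1)$, by \eqref{eq:gauss} and Lemma \ref{lem:orbit}. Thus $\psi_0\ge c>0$.

We now show that $\psi_0=o(1)$. Choose $I$ with $\theta\le\sum_{i\in I}w_i\le2\theta$. The span of the $B_i$, $i\in I$, has complex dimension at most $2\theta m$. So there is an $\F$-subspace $E$ of dimension $\lfloor n/4\rfloor$ with $P_{B_i}P_E=0$ for all $i\in I$. The reflection $R=1-2P_E$ of $\F^n$ preserves $\mu$ and has $\tau(R)=1/2+o(1)$. By \eqref{eq:gauss} there is a point $x$, with frame $v$, such that
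$$\Delta(x)=o(1),\qquad\Delta(Rx)=o(1),\qquad v^*Rv\approx\tfrac12.$$
Let $y=s_x(Rx)$. By both parts of Lemma \ref{lem:orbit}, $\psi(P_y)=\psi_0+o(1)$. But a frame for $y$ is
$$r_xRv=Rv-2v(v^*Rv)\approx Rv-v=-2P_Ev,$$
and $\psi(-2P_Ev)=0$ by the choice of $E$. Hence $\psi_0=o(1)$, a contradiction.
\end{proof}

\appendix
\section{Earlier work and the scope of the method}

The combination of Jordan's theorem with a correction of almost representations goes back to Turing \cite{Tu}. The principle behind Lemma \ref{lem:sym}, that isometries respect point reflections, comes from the Mazur--Ulam theorem; it was developed for groups in \cite{HHMM}. Proposition \ref{prop:linear} should be compared with the work on almost isometries of Euclidean balls in \cite{Ma,Kal}. The division of finite linear groups into imprimitive, small primitive and alternating cases follows Green's treatment of the width of finite transitive sets \cite{Gr}.

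The proof gives no numerical value for $c$. It depends on the classification of finite simple groups through \cite{Co} and \cite{Gr}. In section \ref{sec:large}, however, any bound of the form $e^{o(m^2)}$ for the index in Jordan's theorem would suffice. Lemma \ref{lem:sym} does not use irreducibility, but the rest of the argument does, and we prove nothing here about reducible symmetric spaces.

\end{document}
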